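\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Nbd}{\operatorname{Nbd}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\Conf}{\operatorname{Conf}}
\numberwithin{equation}{section}

\begin{document}

\title[Goeritz groups of stabilized splittings]{The higher genus Goeritz groups of $\mathbb S^2\times\mathbb S^1$ and of stabilized Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Goeritz group of a Heegaard splitting is its group of orientation-preserving symmetries, taken up to isotopy.
We show that a stabilized genus-$g$ splitting has finitely presented Goeritz group exactly when $g\le 2$ or the manifold is the connected sum of $g-1$ copies of $\mathbb S^2\times\mathbb S^1$.
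In particular, the genus-$g$ Goeritz groups of $\mathbb S^2\times\mathbb S^1$, of the $3$-sphere and of lens spaces are not finitely presented for any $g\ge 3$.
\end{abstract}

\maketitle

\section{Introduction}

The {\it Goeritz group} of a Heegaard splitting of a closed orientable $3$-manifold consists of the isotopy classes of orientation-preserving homeomorphisms that carry each of the two handlebodies to itself.
The $3$-sphere, $\mathbb S^2\times\mathbb S^1$ and the lens spaces have only one splitting of each positive genus \cite{Wa,BO}, so one speaks of the genus-$g$ Goeritz group of such a manifold.

Minsky asked when a Goeritz group is finitely generated or finitely presented; see \cite{Gor}.
For reducible splittings of genus two it is always finitely presented.
This was shown for the $3$-sphere in \cite{Goe,Sc1,Ak,Ch}, for $\mathbb S^2\times\mathbb S^1$ by Cho and Koda \cite{CK1}, and in general in \cite{CK2}.
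In higher genus, finite generation is known for once-stabilized splittings of high distance \cite{Jo}, for certain connected sums \cite{CKS,CZ}, and for the genus-$3$ splitting of the $3$-sphere \cite{FS}.
A recent preprint of Iguchi \cite{Ig2} proves it for the $3$-sphere in every genus.
The conjecture that the higher genus Goeritz groups of the $3$-sphere and of lens spaces are finitely presented is recorded in \cite{CK1}.

In this paper we decide finite presentability for all stabilized splittings.
Write $M_k$ for the connected sum of $k$ copies of $\mathbb S^2\times\mathbb S^1$, with $M_0=\mathbb S^3$.

\begin{theorem}\label{thm:main}
Let $\mathcal G$ be the Goeritz group of a stabilized genus-$g$ Heegaard splitting of a closed orientable $3$-manifold $M$.
\begin{enumerate}
\item If $M\cong M_{g-1}$, then $\mathcal G$ is of type $F_\infty$, and in particular is finitely presented.
\item If $g\ge 3$ and $M\not\cong M_{g-1}$, then $\mathcal G$ is not of type $FP_2$, and in particular is not finitely presented.
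\end{enumerate}
\end{theorem}

The case $g=2$ of (1) is the finite presentability proved in \cite{CK1}.
The only stabilized splittings not covered by the theorem have genus two, and their groups are finitely presented by \cite{CK2}.
Since every splitting of genus at least two of the manifolds below is stabilized, we obtain the following, which disproves the conjecture above.

\begin{corollary}
The genus-$g$ Goeritz group of $\mathbb S^2\times\mathbb S^1$, of the $3$-sphere, or of a lens space is finitely presented if and only if $g\le 2$.
\end{corollary}

Thus, by \cite{FS,Ig2}, the higher genus Goeritz groups of the $3$-sphere are finitely generated but not finitely presented.
We do not address finite generation for $\mathbb S^2\times\mathbb S^1$ or for lens spaces.

Theorem \ref{thm:main} conflicts with one statement in the literature.
It is asserted in \cite{Ig1} that the Goeritz group of a once-stabilized splitting of high distance is finitely presented, whereas (2) applies to these splittings.
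We have not traced the discrepancy to a particular step of \cite{Ig1}.
The basic ingredient there, as in \cite{Jo}, is the group of motions of a trivial arc in a handlebody.
Remark \ref{rem:motion} shows, by a short computation that the reader can check on its own, that this group is already not finitely presented.

For (1) we use an action on a contractible complex, with a surgery scheme modelled on \cite{Mc2,Ch}.
For (2) we start from the observation that the two feet of a stabilizing handle can be pushed independently around parallel copies of a meridian.
This produces tori in the second homology of a subgroup $P$ of $\mathcal G$.
We detect them by submanifolds of a Teichm\"uller space, and show that a finite presentation of $\mathcal G$ would avoid one of these submanifolds.
The intersection count is in the spirit of McCullough's work on twist groups \cite{Mc1}.
Related failures of finite presentability for groups of automorphisms of free groups were found in \cite{KM,DP}.

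Throughout, $(V,W;\Sigma)$ is a Heegaard splitting, and $\mathcal G$ is identified with the subgroup of $\Mod(\Sigma)$ of classes that extend over both $V$ and $W$.
A {\it curve} is an essential, non-peripheral simple closed curve, and $T_c$ is the Dehn twist about a curve $c$.
Two curves or arcs {\it cross} if their geometric intersection number $i(\cdot,\cdot)$ is positive.
A {\it meridian} of a handlebody is a curve bounding a disk in it, and a {\it cut system} is a set of disjoint meridians whose disks cut it into one ball.
A properly embedded arc is {\it trivial} if it is parallel into the boundary.
We write $\Nbd(X)$ for a regular neighborhood and $\cl(X)$ for the closure of $X$.

\section{Disk-busting curves in a handlebody}

Let $c$ be a curve in an orientable surface $X$ of finite type with $\chi(X)<0$.
For curves or essential proper arcs $u,v$ crossing $c$, let $d^X_c(u,v)$ be the distance between their projections to the annular complex of $c$ \cite[Section 2.4]{MM}.
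Up to a universal additive error, this counts the intersections, in the annular cover associated with $c$, of geodesic lifts of $u$ and $v$ that cross the core.
We write $\approx$ for equality up to such an error, and use the following standard facts.
\begin{itemize}
\item[(T1)] The function $d_c^X$ satisfies the triangle inequality, and $d_c^X(u,v)$ is bounded in terms of $i(u,v)$.
If $T_Q$ is the product of the twists about the components of a multicurve $Q\supset c$, then $d_c^X(u,T_Q^nu)\approx|n|$.
\item[(T2)] If $X$ is closed and hyperbolic and $d_c^X(u_j,v)\to\infty$, then the geodesics $u_j$ follow $c$ arbitrarily closely along arbitrarily long subarcs.
\item[(T3)] Let $X'$ be a complementary component of a multicurve, containing $c$ as a non-peripheral curve.
Let $u,v$ be curves meeting the multicurve minimally, and let $u',v'$ be components of $u\cap X'$, $v\cap X'$ that cross $c$.
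Then $d_c^X(u,v)\approx d_c^{X'}(u',v')$.
\end{itemize}
For (T3), note that the annular cover of $X'$ is the complement of disjoint half-planes in that of $X$, and that two geodesics meet at most once in a half-plane.

A multicurve in the boundary of a handlebody is {\it disk-busting} if it crosses every meridian.
The last assertion of the next lemma is known in a stronger form \cite[Theorem 10.1]{MS}.

\begin{lemma}\label{lem:wave}
Let $Q$ be a disk-busting multicurve for a handlebody $H$ of genus at least two.
Let $u_j$ be curves such that, for each component $c$ of $Q$, we have $d_c^{\partial H}(u_j,v_c)\to\infty$ for some fixed curve $v_c$.
Then $u_j$ is disk-busting for all large $j$.
In particular, if a curve $c$ is disk-busting and $d$ crosses $c$, then $d_c^{\partial H}(e,d)$ is bounded as $e$ ranges over the meridians of $H$.
\end{lemma}

\begin{proof}
Choose a cut system $\mathcal M$ minimizing $i(\mathcal M,Q)$, make all curves geodesic, and let $\Pi$ be the planar surface obtained by cutting along $\mathcal M$.
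No component of $Q$ is a meridian, so each crosses $\mathcal M$.
By (T2), for large $j$ every arc of $Q\cap\Pi$ is parallel to an arc of $u_j\cap\Pi$.

Suppose that a meridian $e$ does not cross $u_j$.
If $e$ did not cross $\mathcal M$, then it would not cross $Q$ either, which is impossible.
So an outermost arc argument gives an essential arc $\omega$ of $e\cap\Pi$ with both ends on one side of a curve $m\in\mathcal M$.
Since $\omega$ misses $u_j$, it can be properly isotoped off $Q$.
Surgery on $m$ along $\omega$ then gives meridians $m_1,m_2$ with $i(m_1,Q)+i(m_2,Q)\le i(m,Q)$.
One of them, say $m_1$, can replace $m$ in the cut system.
As $i(m_2,Q)>0$, this contradicts the choice of $\mathcal M$.
The last assertion follows because a meridian is not disk-busting.
\end{proof}

\begin{lemma}\label{lem:exists}
Let $(V_0,W_0;S)$ be a genus-$k$ Heegaard splitting, $k\ge2$, of a manifold other than $M_k$.
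Then some non-separating meridian of $W_0$ is disk-busting for $V_0$.
\end{lemma}

\begin{proof}
Among the pants decompositions of $S$ by meridians of $W_0$, choose $Q$ containing the fewest meridians of $V_0$.
Not all of its curves are meridians of $V_0$, since the manifold is not $M_k$.
Suppose that some are.
Then some pair of pants has a cuff $e$ that is a meridian of $V_0$ and a cuff $b$ that is not.
The two sides of $e$ lie in different pairs of pants, for otherwise $b$ would be a band sum of two copies of $e$.
These form a $4$-holed sphere $Y$, all of whose curves are meridians of $W_0$.
Choose a basis $\beta_1,\beta_2,\beta_3$ of $\pi_1(Y)$, with $\beta_1$ representing $b$, such that $\beta_1\beta_2$, $\beta_2\beta_3$ and $\beta_1\beta_3$ are represented by curves of $Y$.
If all three died in the free group $\pi_1(V_0)$, then so would $\beta_1^2$, and hence $\beta_1$.
So $e$ can be replaced by a curve that is not a meridian of $V_0$, a contradiction.

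Thus $Q$ contains no meridian of $V_0$, and being a pants decomposition it is disk-busting for $V_0$.
Some pseudo-Anosov map of $S$ extends over $W_0$ \cite{FL}, so there is a non-separating meridian $c_0$ of $W_0$ crossing every curve of $Q$.
By (T1) and Lemma \ref{lem:wave}, $T_Q^j(c_0)$ is as required for large $j$.
\end{proof}

We fix the following notation until the end of Section \ref{sec:motions}.
Let $H$ be a handlebody of genus $k\ge2$ with boundary $S$, and let $C$ be a non-separating disk in $H$ with boundary $c$.
Extend $c$ to a cut system, and let $t,x_1,\dots,x_{k-1}$ be a dual basis of $F=\pi_1(H)$, with $t$ dual to $C$.
Put
$$x=x_{k-1},\qquad w=t\,(tx_1)(tx_2)\cdots(tx_{k-1})\,t .$$
Let $\gamma\subset S$ be an oriented curve representing $x$ that meets the cut system in a single point.
In particular, $\gamma$ misses $c$.

Let $\widetilde\gamma$ be the $x$-invariant lift of $\gamma$ to the universal cover $\widetilde H$.
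An oriented arc in $H$ with ends on $\gamma$ has {\it type} $u\in F$ if it has a lift running from $\widetilde\gamma$ to $u\widetilde\gamma$.
The type is well defined as a double coset $\langle x\rangle u\langle x\rangle$.

\begin{lemma}\label{lem:busting}
If $\tau$ is a trivial arc of type $w$, then $c$ is disk-busting for the handlebody $H'=\cl(H-\Nbd(\tau))$.
\end{lemma}

\begin{proof}
Let $J$ be the kernel of $\pi_1(H')\to F$.
Its abelianization is the free left $\mathbb ZF$-module generated by a small circle linking a lift $\widetilde\tau$ of $\tau$, which we take to run from $\widetilde\gamma$ to $w\widetilde\gamma$.
We identify this module with $\mathbb ZF$.
Let $\widetilde C$ be the lift of $C$ dual to the edge $[1,t]$ of the Cayley tree.
Put $w_0=1$, $w_1=t$, and $w_{j+1}=w_jtx_j$ for $1\le j\le k-1$.
The arc $\widetilde\tau$ has algebraic intersection number $1$ with each $w_j\widetilde C$, and $0$ with every other lift of $C$.
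Hence $\partial\widetilde C$ represents
$$\pm(w_0^{-1}+w_1^{-1}+\dots+w_k^{-1})\in\mathbb ZF .$$
In particular, $c$ is non-trivial in $\pi_1(H')$.

Suppose that $c$ is not disk-busting.
Then it is conjugate into a proper free factor $A$ of $\pi_1(H')$.
By Nielsen's theorem \cite[Proposition I.2.12]{LS}, $A=A_0*A_1$, where $A_0$ injects into $F$ and $A_1\subset J$.
Here $A_1\neq1$, because $c$ lies in $J$.
The quotient of $\pi_1(H')$ by the normal closure of $A_1$ is free of rank $k+1-\operatorname{rank}A_1$, and it maps onto $F$.
So $A_1=\langle z\rangle$ is cyclic and, free groups being Hopfian, $z$ normally generates $J$.
The class of $z$ is therefore a unit of $\mathbb ZF$, and so equals $\pm h$ for some $h\in F$.

Let $\bar A$ be the image of $A$ in $F$; it has rank at most $k-1$.
Since $A\cap J$ is the normal closure of $z$ in $A$, the class of $\partial\widetilde C$ is supported in $h'\bar Ah$ for some $h'\in F$.
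Thus $h'\bar Ah'^{-1}$ contains all the elements $w_j^{-1}w_{j+1}$.
These are $t,tx_1,\dots,tx_{k-1}$, which generate $F$, a contradiction.
\end{proof}

\section{Motions of a trivial arc in a handlebody}\label{sec:motions}

Let $\tau$ be a trivial arc in $H$ from $p$ to $q$, and let $\Mod(S,p,q)$ be the mapping class group of $S$ fixing $p$ and $q$.
Let $P$ be the subgroup of classes that are trivial in $\Mod(S)$ and extend to a homeomorphism of $H$ preserving $\tau$.
Up to index two, this is the group that Scharlemann \cite{Sc2} proved to be finitely generated.

Let $\mathcal Y$ be the Teichm\"uller space of $(S,p,q)$.
We regard it as the space of hyperbolic metrics on the \emph{closed} surface $S$, modulo diffeomorphisms isotopic to the identity relative to $p$ and $q$.
Choose a smooth family of metrics $h_s$ representing the points $s\in\Teich(S)$, such that $\gamma$ is geodesic for each $h_s$.
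Every point of $\mathcal Y$ is represented by a metric $\phi^*h_s$ with $\phi$ isotopic to the identity of $S$.
Sending it to $(s,\phi(p),\phi(q))$ exhibits $\mathcal Y$ as the universal cover of $\Teich(S)\times\Conf_2(S)$, where $\Conf_2$ denotes the space of ordered pairs of distinct points; see \cite{EE}.
The group $P$ acts by deck transformations on the contractible manifold $\mathcal Y$, so $H_2(P)=H_2(\mathcal Y/P)$.

Let $\mathcal Z\subset\mathcal Y$ be the preimage of $\Teich(S)\times\Conf_2(\gamma)$.
It is a closed submanifold of codimension two, with a $P$-invariant co-orientation.
At a point $\phi^*h_s$ of $\mathcal Z$, extend $\phi$ to a diffeomorphism of $H$ isotopic to the identity.
Then $\phi(\tau)$ has its ends on $\gamma$, and we call its type the type of the point.
The type is locally constant and $P$-invariant.
So intersection with the part of $\mathcal Z/P$ of type $u$ defines a homomorphism
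$$\ell_u\colon H_2(P)\to\mathbb Z .$$
Any two trivial arcs are ambient isotopic, and an ambient isotopy identifies all of these objects for the two arcs.
We are therefore free to reposition $\tau$.

\begin{lemma}\label{lem:torus}
Let $v$ be a member of a basis of $F$ in which $x$ is a positive word ending with $v^n$.
Then there is $\zeta\in H_2(P)$ such that $\ell_{v^j}(\zeta)\ne0$ for $0<j<n$.
\end{lemma}

\begin{proof}
Every automorphism of $F$ is induced by a homeomorphism of $H$, so some cut system is dual to this basis.
Let $m$ be its curve dual to $v$, taken transverse to $\gamma$.
Let $R=D^2\times[0,1]$ be a thin neighborhood of a disk bounded by $m$, so that $\gamma$ meets $R$ in vertical segments.
Position $\tau$ as the union of a radius at height $1/3$, the segment $\{0\}\times[1/3,2/3]$, and a radius at height $2/3$.

Choose bump functions $\chi_1,\chi_2$ with disjoint supports in $(0,1)$ and $\chi_1(1/3)=\chi_2(2/3)=1$.
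Let $\phi_{\theta,\theta'}$ be the diffeomorphism of $H$, supported in $R$, that rotates the disk at height $r$ through the angle $\theta\chi_1(r)+\theta'\chi_2(r)$.
Since $\phi_{2\pi,0}$ and $\phi_{0,2\pi}$ fix $\tau$, they represent elements of $P$.
For a fixed $s$, the map $(\theta,\theta')\mapsto\phi_{\theta,\theta'}^*h_s$ thus descends to a map of a torus into $\mathcal Y/P$.
Let $\zeta$ be its class.

The torus meets $\mathcal Z/P$ transversely, once for each ordered pair of points of $m\cap\gamma$.
Up to a global sign, the sign of such an intersection is the product of the signs of the two points.
Its type is that of an arc in $R$ joining them.
Let $\widetilde m$ be the lift of $m$ dual to the edge $[v^{-1},1]$ of the Cayley tree for our basis.
Let $\iota(u)$ be the algebraic intersection number of $u\widetilde\gamma$ with $\widetilde m$.
Then
$$\ell_{v^j}(\zeta)=\pm\sum\iota(u)\,\iota(u'),$$
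summed over the pairs of cosets $u\langle x\rangle,u'\langle x\rangle$ with $u^{-1}u'\in\langle x\rangle v^j\langle x\rangle$.

Since $x$ is a positive word, we can orient $\widetilde m$ so that $\iota(u)$ is $1$ when the axis of $uxu^{-1}$ contains $[v^{-1},1]$, and is $0$ otherwise.
So no term of the sum is negative.
The axis of $x$ contains $[v^{-n},1]$, which gives $\iota(1)=\iota(v^j)=1$ for $0<j<n$.
Hence the sum is positive.
\end{proof}

\begin{remark}\label{rem:motion}
A $2$-cycle is compact, so it is detected by $\ell_u$ for only finitely many types $u$.
Apply Lemma \ref{lem:torus} to $v=t$ and the basis $\{t,\,xt^{-n},\,x_1,\dots,x_{k-2}\}$, for every $n$.
We find that $\ell_{t^j}\neq0$ for all $j>0$, and these types are distinct.
Thus $H_2(P)$ has infinite rank, and $P$ is not finitely presented.
\end{remark}

\begin{lemma}\label{lem:Z}
We can position $\tau$ as an arc of type $w$ with ends on $\gamma$, so that some component $Z$ of $\mathcal Z$ has the following properties.
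\begin{enumerate}
\item Every point of $Z$ is represented by a metric for which $\gamma$ is geodesic.
\item The image of $Z$ in $\mathcal Y/P$ has non-zero intersection number with some class in $H_2(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
From the definition of $w$ we have
$$x=t^{-1}(x_{k-2}^{-1}t^{-1})\cdots(x_1^{-1}t^{-1})\,t^{-1}\,w\,t^{-1}.$$
Put $y=t^{-1}w^{-2}$, so that $t^{-1}=yw^2$.
Then $\{w,y,x_1^{-1},\dots,x_{k-2}^{-1}\}$ is a basis of $F$ in which $x$ is a positive word ending with $w^2$.
By Lemma \ref{lem:torus} we have $\ell_w\ne0$, so some component $Z$ of type $w$ satisfies (2).

Take a point $\phi^*h_s$ of $Z$ and replace $\tau$ by $\phi(\tau)$.
Now $\tau$ has type $w$, and $Z$ contains $h_s$.
Along a path in $Z$ starting at $h_s$, the geodesic homotopic to $\gamma$ moves by an isotopy relative to $p$ and $q$.
Isotopy extension gives (1).
\end{proof}

\section{The complex of reducing curves}

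In this section $(V,W;\Sigma)$ is a genus-$(k+1)$ splitting of $M=M_k$, where $k\ge1$.
A curve is {\it reducing} if it is a meridian of both $V$ and $W$.
By \cite{Ha,Wa}, a splitting of $M_k$ is determined up to homeomorphism by its genus.
In particular, non-separating reducing curves exist.

\begin{lemma}\label{lem:disjoint}
If a meridian $e$ of $V$ is disjoint from a meridian $f$ of $W$, then $e$ or $f$ is reducing.
\end{lemma}

\begin{proof}
Suppose that neither is.
By a {\it decomposition} we mean a closed surface $\Theta$ dividing $M$ into $M_-$ and $M_+$, together with a handlebody $H_N$ inside each component $N$ of $M_-$ and $M_+$, such that $N$ is built from $H_N$ by adding a collar and $2$- and $3$-handles.
Call $N$ {\it deficient} if $\pi_1(H_N)\to\pi_1(N)$ is not injective.
Consider the decompositions in which both $M_-$ and $M_+$ have a deficient component and
\begin{equation}\label{eq:euler}
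\sum_N\chi(\partial H_N)-\chi(\Theta)=\chi(\Sigma).
\end{equation}
One is obtained by compressing $\Sigma$ along disks $D\subset V$ and $E\subset W$ bounded by $e$ and $f$.
Here $M_-=\cl(V-\Nbd(D))\cup\Nbd(E)$ has a deficient component because $f\ne1$ in $\pi_1(V)$, and likewise for $M_+$.
Choose such a decomposition minimizing the sum of the squares of the genera of the components of $\Theta$.

Suppose that some component of $\Theta$ is not a sphere.
Since $\pi_1(M)$ is free, $\Theta$ has a compressing disk $\Delta$, say in a component $N$ of $M_-$.
We apply Casson and Gordon's form of Haken's lemma \cite[Lemma 1.1]{CG} to $N$, with its boundary spheres temporarily capped off.
It allows us to assume that $\Delta$ meets $\partial H_N$ in one circle and misses a complete disk system of the complementary compression body.

Cut both $N$ and $H_N$ along $\Delta$, and add $\Nbd(\Delta)$ to $M_+$ as a $2$-handle.
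This gives a new decomposition satisfying \eqref{eq:euler}.
A deficient component of $M_+$ remains deficient.
The map $\pi_1(H_N)\to\pi_1(N)$ is the free product of the corresponding maps for the pieces, and possibly of the identity of $\mathbb Z$.
So $M_-$ also still has a deficient component.
This contradicts minimality.

Thus $\Theta$ is a union of spheres.
Let $b$ be the first Betti number of its dual graph, $g_N$ the genus of $H_N$, and $k_N$ the rank of the free group $\pi_1(N)$.
Then $k=b+\sum k_N$, while \eqref{eq:euler} gives $k+1=b+\sum g_N$.
But $k_N\le g_N$, with strict inequality when $N$ is deficient, and there are at least two deficient components.
This is a contradiction.
\end{proof}

Let $\mathcal R$ be the full subcomplex of the curve complex of $\Sigma$ spanned by the non-separating reducing curves.

\begin{theorem}\label{thm:contractible}
The complex $\mathcal R$ is contractible.
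\end{theorem}

\begin{proof}
Fix a vertex $r$.
Let $\mathcal V$ be a finite set of vertices, some of which cross $r$, and realize $r$ and all of these by geodesics.
We will find $v\in\mathcal V$ and a vertex $v'$ with $i(v',r)<i(v,r)$, such that $v'$ crosses neither $v$ nor any member of $\mathcal V$ disjoint from $v$.
This suffices.
Indeed, if $\mathcal V$ is the vertex set of the image of a simplicial map of a sphere, then replacing $v$ by $v'$ gives a homotopic map, and after finitely many steps the image lies in the star of $r$.

A {\it $V$-wave} for $v\in\mathcal V$ is the closure $\omega$ of a component of $r-v$ such that the union of $\omega$ with a subarc of $v$ is null-homotopic in $V$.
The choice of subarc does not matter.
Two null-homotopic loops of this kind have zero algebraic intersection number, so $\omega$ meets $v$ from the same side at both ends.
Hence surgery on $v$ along $\omega$ gives two meridians of $V$.
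We define $W$-waves in the same way.
Outermost arcs show that a vertex crossing $r$ has waves of both kinds.
We also need the following observation.
\begin{itemize}
\item[($*$)] If $\omega$ is a $V$-wave for $v$, and $v_1\in\mathcal V$ is disjoint from $v$ and meets $\omega$, then $v_1$ has a $V$-wave in the interior of $\omega$. The same holds for $W$.
\end{itemize}
To see this, take a disk bounded by a curve obtained by surgery along $\omega$, and intersect it with a disk bounded by $v_1$.
The first disk has at least two outermost subdisks, and one of them meets $\Sigma$ only inside $\omega$.

Among all triples $(v,\omega,\omega')$, where $\omega$ is a $V$-wave and $\omega'$ is a $W$-wave for $v\in\mathcal V$, choose one minimizing the larger of the two lengths.
Below, $v_1$ denotes any member of $\mathcal V$ disjoint from $v$.

\smallskip
\noindent{\it Case 1: one of the two arcs, say $\omega$, is a wave of both kinds.}
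Surgery along $\omega$ gives two reducing curves, each with fewer intersections with $r$ than $v$ has.
Let $v'$ be a non-separating one.
If $v_1$ met $\omega$, then by ($*$) it would have waves of both kinds in the interior of $\omega$, contrary to minimality.
So $v_1$ misses $v'$.

\smallskip
\noindent{\it Case 2: neither arc is a wave of both kinds.}
Surgeries along $\omega$ and $\omega'$ give meridians $e$ of $V$ and $f$ of $W$ that are not reducing.
By Lemma \ref{lem:disjoint} they cannot be made disjoint.
Hence $\omega$ and $\omega'$ meet $v$ from the same side, with linked endpoints, and $e$ meets $f$ once.

The surface $\Nbd(v\cup\omega\cup\omega')$ is a $2$-holed torus with one boundary component parallel to $v$.
Let $v'$ be the other one.
It is a band sum of $v$ and the reducing curve $\partial\Nbd(e\cup f)$, and it is homologous to $v$.
So $v'$ is a vertex of $\mathcal R$, and $i(v',r)\le i(v,r)-4$.

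It remains to see that $v_1$ misses $\omega\cup\omega'$.
If it met both arcs, then ($*$) would contradict minimality.
Suppose that it meets only one, say $\omega$.
Then it has a $V$-wave $\omega_1$ in the interior of $\omega$, and surgery on $v_1$ along $\omega_1$ gives a meridian of $V$ disjoint from $f$.
This meridian is reducing by Lemma \ref{lem:disjoint}.
So $\omega_1$ is also a $W$-wave, and the triple $(v_1,\omega_1,\omega_1)$ contradicts minimality.
\end{proof}

\section{The Goeritz groups of stabilized splittings}

We now prove Theorem \ref{thm:main}, writing $k=g-1$.

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
We use induction on $k$; the group is finite when $k=0$.
A group is of type $F_\infty$ if it acts on a contractible complex with finitely many orbits of cells and with cell stabilizers of type $F_\infty$ \cite{Br}.
We apply this to the action of $\mathcal G$ on $\mathcal R$.

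Cut along the reducing spheres of a simplex $\sigma$ and cap off.
We obtain splittings of genera $g_i$ of manifolds $M_{k_i}$, with marked points on their Heegaard surfaces.
If $b\ge1$ is the first Betti number of the dual graph, then $k=b+\sum k_i$ and $k+1=b+\sum g_i$.
Hence $g_i\in\{k_i,k_i+1\}$ and $k_i<k$.
By the uniqueness of these splittings, there are only finitely many orbits of simplices.

Let $\mathcal G_i$ be the Goeritz group of the $i$-th splitting.
If $g_i=k_i$, it is a handlebody group, which is of type $F_\infty$ by \cite{Mc2}.
If $g_i=k_i+1$, it is of type $F_\infty$ by induction.
Let $\mathcal G_i^*$ be its preimage in the pure mapping class group of the marked surface.
The kernel of $\mathcal G_i^*\to\mathcal G_i$ is an iterated extension of finitely generated free groups and surface groups, so $\mathcal G_i^*$ is of type $F_\infty$.

The stabilizer of $\sigma$ has a subgroup of finite index preserving each curve and its sides.
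This subgroup is an extension of $\prod\mathcal G_i^*$ by the free abelian group of twists about the curves of $\sigma$.
So the stabilizer is of type $F_\infty$, and Theorem \ref{thm:contractible} completes the proof.
\end{proof}

From now on, $k\ge2$ and $(V,W;\Sigma)$ is the stabilization of a genus-$k$ splitting $(V_0,W_0;S)$ of a manifold other than $M_k$.
By Lemma \ref{lem:exists}, choose a non-separating disk $C$ in $W_0$ whose boundary $c$ is disk-busting for $V_0$.
Apply Lemma \ref{lem:Z} with $H=W_0$ to obtain $\gamma$, $\tau$ and $Z$.
All trivial arcs give the same stabilization, so we may assume that
$$V=V_0\cup\Nbd(\tau),\qquad W=\cl(W_0-\Nbd(\tau)).$$
Let $a\subset\Sigma$ bound the cocore disk of the handle $\Nbd(\tau)$, and identify $\Sigma-a$ with $\dot S=S-\{p,q\}$.
Choose a curve $d\subset S-\gamma$ crossing $c$.
We regard $c$ and $d$ as curves in both $S$ and $\Sigma$.
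By Lemma \ref{lem:busting}, $c$ is disk-busting for $W$.

A homeomorphism of $(W_0,\tau)$ representing an element of $P$ restricts to a homeomorphism of $W$ preserving $a$.
Since it is isotopic to the identity on $S$, it extends over $V_0$, and then over $V$.
The resulting class in $\Mod(\Sigma)$ is unique, because no non-trivial power of $T_a$ extends over $W$, as $a\neq0$ in $H_1(W)$.
In this way we regard $P$ as a subgroup of $\mathcal G$.

Fix a finite filling set $\mu$ of curves in $\Sigma$ that contains a cut system of $V$ and a meridian of $W$.
For a set $\nu$ of curves in $\Sigma$, let $\pi(\nu)$ be the set of isotopy classes of arcs and curves in $\dot S$ obtained by intersecting their geodesic representatives with $\Sigma-a$.

\begin{lemma}\label{lem:meridian}
For each $\alpha\in\mathcal G$, some member of $\pi(\alpha\mu)$ is a curve, or a loop based at $p$ or $q$, that represents a meridian of $V_0$ in $S$.
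\end{lemma}

\begin{proof}
The set $\alpha\mu$ contains a cut system $\mathcal M$ of $V$.
If $\mathcal M$ does not cross $a$, then its curves other than $a$ bound disks in $V_0$, and at least one of them is non-zero in $H_1(S)$.

Otherwise, an outermost subdisk cut off by the cocore gives an arc of $\mathcal M$ that closes up to a loop, based at $p$ say, bounding a disk in $V_0$.
Suppose that this loop bounds a disk in $S$.
The disk contains $q$, because the arc is essential in $\dot S$.
Then every arc of $\mathcal M$ issuing from $q$ ends at $p$, so $\mathcal M$ has more endpoints at $p$ than at $q$.
This is impossible, since both numbers equal $i(\mathcal M,a)$.
\end{proof}

\begin{lemma}\label{lem:map}
Suppose that $\mathcal G$ is finitely generated, and let $K$ be obtained from a Cayley graph of $\mathcal G$ by attaching finitely many free orbits of $2$-cells.
Then there are a $P$-equivariant map $\rho\colon K\to\mathcal Y$, a compact set $L\subset\mathcal Y$, and a finite set $\mathcal A$ of arcs and curves in $\dot S$, with the following property.
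For each $y\in\rho(K)$ there are $\alpha\in\mathcal G$ and $f\in\Mod(S,p,q)$ such that $y\in fL$ and $\pi(\alpha\mu)\subset f\mathcal A$.
\end{lemma}

\begin{proof}
The sets $\pi(\alpha\mu)$ fill $\dot S$, and their cardinalities and pairwise intersection numbers within each set are bounded independently of $\alpha$.
So they lie in finitely many orbits of $\Mod(S,p,q)$, and each has finite stabilizer.
Choose $f_\alpha\in\Mod(S,p,q)$ so that $f_\alpha^{-1}\pi(\alpha\mu)$ belongs to a fixed finite list of orbit representatives, and so that $f_{\beta\alpha}=\beta f_\alpha$ for $\beta\in P$.
Let $\mathcal A$ be the union of the sets in this list.

If $\alpha$ and $\alpha'$ are vertices of one cell of $K$, then the intersection numbers between $\alpha\mu$ and $\alpha'\mu$ are uniformly bounded.
The same is then true of $\pi(\alpha\mu)$ and $\pi(\alpha'\mu)$.
Only finitely many arcs and curves have bounded intersection with a given filling set.
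Hence $f_\alpha^{-1}f_{\alpha'}$ lies in a fixed finite set.

Fix $y_0\in\mathcal Y$ and put $\rho(\alpha)=f_\alpha y_0$.
Give each cell of $K$ a base vertex, equivariantly.
Map an edge from its base vertex $\alpha$ to $\alpha'$ to the $f_\alpha$-translate of a path from $y_0$ to $f_\alpha^{-1}f_{\alpha'}y_0$, chosen to depend only on $f_\alpha^{-1}f_{\alpha'}$.
The boundary of a $2$-cell based at $\alpha$ then maps to the $f_\alpha$-translate of one of finitely many loops.
Fill each of these loops once and for all in the contractible space $\mathcal Y$, and extend $\rho$ using translates of the fillings.
This map is $P$-equivariant.
Take $L$ to be the union of the finitely many paths and fillings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Suppose that $\mathcal G$ is of type $FP_2$.
Then the complex $K$ of Lemma \ref{lem:map} can be chosen with $H_1(K)=0$.
It follows that $\rho$ induces a surjection
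\begin{equation}\label{eq:onto}
H_2(K/P)\to H_2(P)=H_2(\mathcal Y/P).
\end{equation}

Since $\tau$ is trivial, there is a disk in $W_0-\tau$ that is isotopic to $C$ in $W_0$.
Let $\Phi$ be the twist along it.
Then $\Phi$ acts on $\Sigma$, on $\dot S$ and on $\mathcal Y$.
It extends over $W$, fixes $a$ and normalizes $P$, and its class in $\Mod(S)$ is $T_c$.
By Lemma \ref{lem:Z} (2), for every $n$ the image of $\Phi^nZ$ in $\mathcal Y/P$ has non-zero intersection number with some homology class.
By \eqref{eq:onto} and equivariance, $\rho(K)$ meets $\Phi^nZ$.

Apply Lemma \ref{lem:map} to a point of this intersection, and translate by $\Phi^{-n}$.
For each $n\ge1$ we obtain $y_n\in Z$, $\alpha_n\in\mathcal G$ and $f_n\in\Mod(S,p,q)$ such that
$$y_n\in f_nL,\qquad \pi(\mu_n)\subset f_n\mathcal A,\qquad\text{where }\mu_n=\Phi^{-n}\alpha_n\mu .$$
We compute the twisting of $\mu_n$ about $c$ in two ways.
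Below, ``bounded'' means bounded independently of $n$.

\smallskip
First we use $V$.
By Lemma \ref{lem:meridian}, some member of $\pi(\mu_n)$ represents a curve $e_n$ in $S$ such that $T_c^n(e_n)$ is a meridian of $V_0$.
As $c$ is disk-busting for $V_0$, the curve $e_n$ crosses $c$, and $d_c^S(T_c^n(e_n),d)$ is bounded by Lemma \ref{lem:wave}.
By (T1),
\begin{equation}\label{eq:large}
d_c^S(e_n,d)\to\infty .
\end{equation}

By Lemma \ref{lem:Z} (1), we can represent $y_n$ by a metric for which $\gamma$ is geodesic.
Let $\hat e_n$ be the geodesic representative of $e_n$ in this metric, pushed slightly off $p$ and $q$ if necessary.
It meets $\gamma$ minimally in $S$.
It is also a curve in $\dot S$, and hence in $\Sigma$.

We claim that the curves $f_n^{-1}\hat e_n$ lie in finitely many isotopy classes in $\dot S$.
Indeed, the curves $f_n^{-1}e_n$ lie in finitely many isotopy classes in $S$, since they come from $\mathcal A$.
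The points $f_n^{-1}y_n$ lie in the compact set $L$.
Finally, a closed geodesic depends continuously on the metric, so near any point of $\mathcal Y$ it determines at most four classes in $\dot S$.
This proves the claim.
Since $\pi(\mu_n)\subset f_n\mathcal A$, it follows that $\hat e_n$ has bounded intersection number with every member of $\pi(\mu_n)$.

\smallskip
Next we use $W$.
Both $\alpha_n$ and $\Phi$ extend over $W$, so $\mu_n$ contains a meridian $b_n$ of $W$.
As $c$ is disk-busting for $W$, the curve $b_n$ crosses $c$, and $d_c^\Sigma(b_n,d)$ is bounded by Lemma \ref{lem:wave}.
Some member of $\pi(\{b_n\})$ crosses $c$, and it has bounded intersection number with $\hat e_n$.
By (T1), and (T3) applied to $\Sigma-a\subset\Sigma$, the distance $d_c^\Sigma(b_n,\hat e_n)$ is bounded.
Therefore
\begin{equation}\label{eq:small}
d_c^\Sigma(\hat e_n,d)\ \text{ is bounded.}
\end{equation}

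\smallskip
Finally, $p$ and $q$ lie on $\gamma$, so $\Omega=S-\gamma$ is an essential subsurface of both $S$ and $\Sigma$.
It contains $c$ and $d$.
The curve $\hat e_n$ meets the boundary of $\Omega$ minimally in both surfaces, because its arcs in $\Omega$ are essential and it passes from one side of $\gamma$ to the other at each crossing.
Let $\epsilon_n$ be a component of $\hat e_n\cap\Omega$ that crosses $c$.
Two applications of (T3) give
$$d_c^S(e_n,d)\approx d_c^\Omega(\epsilon_n,d)\approx d_c^\Sigma(\hat e_n,d).$$
This is incompatible with \eqref{eq:large} and \eqref{eq:small}.
Hence $\mathcal G$ is not of type $FP_2$.
\end{proof}

\end{document}
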